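\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Enveloping algebras of Engel Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Zel'manov's conjecture that if $L$ is an $n$-Engel Lie algebra of
characteristic $p>n$, then the associative algebra generated by $\ad(L)$
satisfies a polynomial identity. The result also holds for $n=p$. It follows
that $L$ is nilpotent of bounded class modulo the sum of its nilpotent ideals,
and that if $L$ has $d$ generators then its dimension is at most exponential
in $d$. We deduce that for each prime $p\geq5$ the order of the largest finite
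$d$ generator group of exponent $p$ is doubly exponential in $d$.
\end{abstract}

\section{Introduction}

Let $L$ be a Lie algebra, and let $A(L)$ be the associative algebra generated
by the operators $\ad(x)$ with $x\in L$. We call $L$ an $n$-Engel algebra when
all these operators have $n$-th power zero. Zel'manov \cite{zel88} proved that
such algebras are nilpotent in characteristic zero, and hence in all
sufficiently large characteristics $p$. Traustason \cite{trau} showed that
$p>5$ is large enough for $n=4$, and Vaughan-Lee \cite{vl5} showed that $p>7$
is large enough for $n=5$. When we only know that $p>n$, the algebra is locally
nilpotent by Kostrikin's theorem \cite{kos59}. But it need not be soluble:
Razmyslov \cite{raz71} gave examples with $n=p-2$ for every $p\geq5$.

Zel'manov conjectured that if $L$ is an $n$-Engel Lie algebra of characteristic
$p>n$ then $A(L)$ is a PI algebra, that is, it satisfies a polynomial identity.
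(See \cite{zelicm}, and Conjecture (c) in the recent account by d'Elb\'{e}e and
Traustason \cite[Section 1.6]{dt}.) Vaughan-Lee and Zel'manov proved this under
the extra assumption that every element of $L$ generates a nilpotent ideal of
bounded class (see \cite[Corollary 2.12]{dt}). That assumption was verified by
Higman \cite{higman} for $n=4$, $p=5$, and by Vaughan-Lee \cite{vl5b} for
$n=5$, $p>3$, but it is not known in general. In this paper we prove the
conjecture without it.

\begin{theorem}\label{main}
For each prime $p$ there is an integer $e(p)$ with the following property. If
$L$ is an $n$-Engel Lie algebra over a field of characteristic $p$, where
$n\leq p$, then $A(L)$ satisfies a multilinear identity of degree $e(p)$.
\end{theorem}

Some restriction on $n$ is needed, as a variant of the example in
\cite[Section 2]{vl5b} shows. Let $p$ be odd, and let $V$ be the polynomial
algebra over GF$(p)$ in variables $t_{ij},z_{ij}$ $(1\leq i<j)$, modulo the
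$p$-th powers of the variables. Let $H$ be spanned by the multiplications by the
variables and by the operators $D_{ij}=z_{ij}\,\partial/\partial t_{ij}$. Then
$H$ is a Lie algebra of class two and $h^{p}=0$ for all $h\in H$. So the split
extension $L$ of the abelian Lie algebra $V$ by $H$ is $(p+2)$-Engel. Given
$k\geq2$, set
\[
a_{j}=\prod_{i<j}D_{ij}\prod_{j<l\leq k}t_{jl}\qquad(1\leq j\leq k).
\]
Applying $a_{1},a_{2},\ldots,a_{k}$ to $1\in V$ in this order gives
$\prod_{i<j\leq k}z_{ij}\neq0$, and applying them in any other order gives zero.
So $A(L)$ is not a PI algebra. We do not know what happens for $n=p+1$.

Theorem \ref{main} shows that much of the global nilpotence theorem survives in
spite of Razmyslov's examples. We write $\gamma_{k}$ for the $k$-th term of the
lower central series.

\begin{theorem}\label{fitting}
If $L$ is as in Theorem \ref{main}, then every element of $\gamma_{e(p)}(L)$
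generates a nilpotent ideal of $L$.
\end{theorem}

We do not settle Zel'manov's stronger conjecture that this holds for every
element of $L$. However Theorem \ref{main} is enough to control the size of
finitely generated algebras.

\begin{theorem}\label{dimension}
For each prime $p$ there is a constant $C$ such that if $L$ is as in Theorem
\ref{main} and has $d$ generators, then $\dim L\leq C^{d}$.
\end{theorem}

Let $R(d,p)$ be the largest finite $d$ generator group of exponent $p$. The
general bound of Vaughan-Lee and Zel'manov \cite{vz} for its order is a tower of
exponentials whose height grows with $p$. Much better bounds follow from
\cite{higman} for $p=5$ and from \cite{vl94} for $p=7$. We find the true rate of
growth in $d$ for every $p\geq5$.

\begin{theorem}\label{groups}
For each prime $p\geq5$ there is a constant $C$ such that
\[
p^{2^{d}-1}\leq|R(d,p)|\leq p^{C^{d}}\qquad\text{for all }d\geq1.
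\]
\end{theorem}

The lower bound is an easy consequence of Razmyslov's work, and it is the upper
bound which is new. Our proofs do not give explicit values for $e(p)$ or $C$.

We prove Theorem \ref{main} by induction on $n$ in a universal associative
algebra $A$, which is defined in Section 2. In Section 3 we define an ideal $R$
such that $A$ is a PI algebra if $R=A$, and we show that $A/R$ is a PI algebra.
In Section 4 we use the symmetric group to show that no non-zero element of
$A/R$ is annihilated by all the generators. Section 5 gives a criterion for an
element to lie in $R$. In Section 6 we assume that $R\neq A$, and use
Kostrikin's theorem to construct an element outside $R$ which satisfies the
criterion. The other theorems are proved in Sections 7 and 8.

\section{Enveloping algebras}

Lie products are left-normed, and operators act on the right. We will use the
following known results.

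\begin{enumerate}
\item (Kostrikin \cite{kos59}, \cite{kos}; see also \cite{vlbook}.) A
$(p-1)$-Engel Lie algebra of characteristic $p$ is locally nilpotent, and if it
is non-zero then it has a non-zero abelian ideal.

\item (Regev \cite{regev}, Latyshev \cite{lat}.) The tensor product of two PI
algebras is a PI algebra. If an algebra satisfies a multilinear identity of
degree $k$, then the multilinear polynomials in $N$ variables span a space of
dimension at most $k^{2N}$ modulo its identities.

\item (The combinatorial step in \cite{lat}.) A sequence with no strictly
decreasing subsequence of length $k$ is a union of $k-1$ non-decreasing
subsequences. So at most $k^{2N}$ permutations of $N$ letters have no decreasing
subsequence of length $k$.
\end{enumerate}

Suppose that $L$ is a Lie subalgebra of an associative algebra of characteristic
$p$, and that $y^{n}=0$ for all $y\in L$. Linearizing, we have
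\begin{equation}\label{lin}
\sum_{\sigma\in\Sym(n)}y_{\sigma(1)}y_{\sigma(2)}\ldots y_{\sigma(n)}=0
\qquad(y_{i}\in L),
\end{equation}
and for $n<p$ this is equivalent to the original identity. If $n\leq p$ then
(\ref{lin}) also holds with $p$ in place of $n$. Setting all but one of the
variables equal to $y$, we obtain
\begin{equation}\label{engel}
[z,\underbrace{y,\ldots,y}_{p-1}]=\sum_{i=0}^{p-1}y^{i}zy^{p-1-i}=0
\qquad(y,z\in L).
\end{equation}
So $L$ is $(p-1)$-Engel. The next lemma is classical (see \cite{higgins},
\cite{kos}).

\begin{lemma}\label{width}
If $n<p$ then any product $y_{1}y_{2}\ldots y_{N}$ of elements of $L$ is a
linear combination of products of fewer than $n$ Lie monomials, with each
$y_{i}$ occurring once in each product. A product of $n$ commuting elements of
$L$ is zero.
\end{lemma}

\begin{proof}
Interchanging two adjacent factors alters a product by a product with fewer
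factors, one of which is their commutator. So (\ref{lin}) expresses
$n!\,y_{1}\ldots y_{n}$ in terms of shorter products, and these vanish if the
$y_{i}$ commute.
\end{proof}

Let $F$ be the algebraic closure of GF$(p)$. For $1\leq n<p$ let $A_{n}$ be the
free associative algebra with 1 over $F$ on generators $x_{1},x_{2},\ldots$,
modulo the ideal generated by the $n$-th powers of all Lie elements. Most of the
paper is taken up with the proof of the following result.

\begin{theorem}\label{universal}
If $n<p$ then $A_{n}$ is a PI algebra.
\end{theorem}

Since $A_{1}=F$, we assume that $2\leq n<p$, and that $A_{n-1}$ satisfies a
multilinear identity of degree $e$. Until the end of the proof we write
$A=A_{n}$, and we let $L$ be the Lie subalgebra of $A$ generated by the $x_{i}$.
Note that $A$ is countable. By (\ref{engel}), Kostrikin's theorem and Lemma
\ref{width}, any finite subset of $L$ generates a nilpotent associative algebra
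(without 1).

The inductive hypothesis enters through the next lemma.

\begin{lemma}\label{drop}
Let $v$ be an element of a right $A$-module, and let $H$ be a Lie subalgebra of
$L$ with $vH=0$. Then $V=vL$ is an $H$-module, and the algebra of operators on
$V$ generated by $1$ and $H$ is a homomorphic image of $A_{n-1}$. Furthermore
$vA$ has a series of $H$-submodules whose factors are homomorphic images of the
tensor powers $V^{\otimes j}$, $j=0,1,\ldots,n-1$.
\end{lemma}

\begin{proof}
If $y\in L$ and $h\in H$ then $vyh=v[y,h]\in V$. Also
$\sum_{i=0}^{n-1}h^{i}yh^{n-1-i}=0$ by (\ref{lin}), and applying this to $v$
gives $vyh^{n-1}=0$. This proves the first statement.

Let $W_{j}$ be the span of the elements $vy_{1}\ldots y_{i}$ with $i\leq j$ and
$y_{1},\ldots,y_{i}\in L$, and let $W_{-1}=0$. By Lemma \ref{width},
$W_{n-1}=vA$. Modulo $W_{j-1}$ the element $vy_{1}\ldots y_{j}$ is symmetric in
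$y_{1},\ldots,y_{j}$, and so it depends only on $vy_{1},\ldots,vy_{j}$. Since
\[
vy_{1}\ldots y_{j}h=\sum_{i=1}^{j}vy_{1}\ldots[y_{i},h]\ldots y_{j},
\]
we have a homomorphism of $H$-modules from $V^{\otimes j}$ onto $W_{j}/W_{j-1}$.
\end{proof}

\section{Null ideals}

By a \emph{verbal ideal} of an associative algebra we mean the ideal $T(f)$
generated by all the values of some non-zero multilinear polynomial $f$. The
intersection of two verbal ideals contains a third, since we can multiply the
two polynomials, written in disjoint variables.

We say that an ideal $I$ is \emph{null} if $IT$ is nilpotent for some verbal
ideal $T$. Since $(I\cap T)^{2}\subseteq IT\subseteq I\cap T$, it is equivalent
to ask that $I\cap T$ be nilpotent. The following facts are immediate, and we
use them without comment. Ideals contained in null ideals are null, and so are
finite sums of null ideals. If a product $I_{1}I_{2}\ldots I_{k}$ is null then
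$I_{1}\cap I_{2}\cap\ldots\cap I_{k}$ is null. If $I\cap T$ is null for some
verbal ideal $T$ then $I$ is null.

Let $R$ be the union of the null ideals of $A$. So $R$ is an ideal, and $a\in R$
if and only if $(aT)^{M}=0$ for some verbal ideal $T$ and some $M$. If $1\in R$
then some verbal ideal is nilpotent, and $A$ is a PI algebra. So our aim is to
show that $R=A$.

Any map from the generators $x_{i}$ into $L$ extends to an endomorphism of $A$,
which we call a \emph{substitution}. A subspace is \emph{invariant} if it is
closed under all substitutions. Verbal ideals are invariant. If $T$ is verbal
and $\theta$ is a substitution then
\begin{equation}\label{subst}
(aT)^{M}=0\quad\text{implies}\quad((a\theta)T)^{M}=0.
\end{equation}
To see this, take any $M$ elements of $T$, and rename their generators so that
none of them occurs in $a$. Then apply a substitution which agrees with $\theta$
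on the generators in $a$ and undoes the renaming. In particular $R$ is
invariant.

\begin{lemma}\label{quotient}
$A/R$ is a PI algebra.
\end{lemma}

\begin{proof}
By Regev's theorem the algebras $A_{n-1}^{\otimes j}$ with $j<n$ satisfy a
common multilinear identity $g$. Take a finite set of generators of $A$, and let
$H$ and $U$ be the Lie algebra and the associative algebra without 1 which they
generate. Then $U^{k}=0$ for some $k$. Let $w$ be a product of $n$ values of $g$
on $F+U$. For $i\geq0$ the right module $U^{i}A/U^{i+1}A$ (where $U^{0}=F$) is
generated by elements $v$ with $vH=0$. Each value of $g$ on $F+U$ annihilates
the factors of the series in Lemma \ref{drop}, and so $vAw=0$. Hence
$U^{i}Aw\subseteq U^{i+1}A$ for all $i$, so that $(Aw)^{k}=0$ and $w\in R$.
Thus $A/R$ satisfies the product of $n$ copies of $g$ in disjoint variables.
\end{proof}

We also need a test for an ideal to be null. The identities in the next lemma
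are of the kind known as sparse identities, and the exchange of variables in the
proof is in the spirit of Razmyslov's use of Capelli identities \cite{razbook}.

\begin{lemma}\label{sparse}
Let $I$ be an ideal of an associative algebra $B$ with $1$. Suppose that there
are scalars $\alpha_{\sigma}$, not all zero, such that
\begin{equation}\label{sp}
\sum_{\sigma\in\Sym(r)}\alpha_{\sigma}\,
c_{1}z_{\sigma(1)}c_{2}z_{\sigma(2)}\ldots c_{r}z_{\sigma(r)}=0
\end{equation}
for all $c_{i}\in I$ and $z_{i}\in B$. Then $I$ is null.
\end{lemma}

\begin{proof}
We use induction on $r$. If $r=1$ then $I=0$. Let $r>1$. After renumbering the
$z_{i}$ we may assume that $\alpha_{\sigma}\neq0$ for some $\sigma$ fixing $r$.
Let $J$ be the ideal generated by all the elements
\[
\omega=\sum_{\sigma(r)=r}\alpha_{\sigma}\,
c_{1}z_{\sigma(1)}\ldots c_{r-1}z_{\sigma(r-1)}.
\]
By induction, applied to $B/J$, we have $(IT')^{k}\subseteq J$ for some verbal
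ideal $T'$ and some $k$.

Fix one of the elements $\omega$. Taking $c_{r}=c$ and $z_{r}=y$ in (\ref{sp})
gives a formula
\begin{equation}\label{exchange}
\omega cy=\sum_{\mu}d_{\mu}\,y\,d_{\mu}'\,c\,d_{\mu}''\qquad(c\in I,\ y\in B),
\end{equation}
where $d_{\mu}\in I$ and $d_{\mu}',d_{\mu}''\in B$ do not depend on $c$ or $y$.
Now consider a product
\[
\omega_{1}a_{1}\omega_{2}a_{2}\ldots\omega_{r}a_{r}\,c\,y_{1}y_{2}\ldots y_{r}
\]
with $c\in I$ and $a_{i},y_{i}\in B$. Apply (\ref{exchange}) to $\omega_{1}$ and
$y_{1}$, then to $\omega_{2}$ and $y_{2}$, and so on. At each step the factor
between $\omega_{i}$ and $y_{i}$ lies in $I$. We obtain a sum of terms
$c_{1}y_{1}c_{2}y_{2}\ldots c_{r}y_{r}a$, where $c_{i}\in I$ and $a\in B$ do not
depend on the $y_{i}$. So by (\ref{sp}) the product becomes zero when we replace
$y_{1}\ldots y_{r}$ by
$f=\sum_{\sigma}\alpha_{\sigma}y_{\sigma(1)}\ldots y_{\sigma(r)}$. This shows
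that $J^{r}I\,T(f)=0$. If $T$ is a verbal ideal contained in $T'\cap T(f)$ then
$(IT)^{kr+1}=0$.
\end{proof}

\section{The symmetric group}

In characteristic zero the symmetric group is used in \cite{zel88} and
\cite{vl5} through the decomposition of its group algebra. The group algebra
$F\Sym(N)$ is not semisimple for $N\geq p$, but one large block of defect zero
will be enough for us.

\begin{lemma}\label{block}
For every constant $C$ there is an integer $N$ and a non-zero element
$\varepsilon\in F\Sym(N)$ which annihilates every module whose simple sections
all have dimension at most $C^{N}$.
\end{lemma}

\begin{proof}
Take the Young diagram with rows of lengths $(p-1)k,(p-1)(k-1),\ldots,p-1$, so
that $N=(p-1)k(k+1)/2$. The cell in the row of length $(p-1)a$ and in column
$(p-1)(b-1)+c$, where $1\leq b\leq a$ and $1\leq c\leq p-1$, has hook length
$p(a-b+1)-c$. So all the hook lengths are prime to $p$ and less than $pk$. By
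the hook formula, the corresponding character has defect zero and has degree
\[
q\geq N!/(pk)^{N}\geq(k/12)^{N}.
\]
Hence $F\Sym(N)$ has a block isomorphic to the algebra of $q\times q$ matrices
(see \cite{jk}). Choose $k>12C$, and let $\varepsilon$ be the identity element
of this block.
\end{proof}

\begin{proposition}\label{cancel}
Let $v\in A$, and let $x$ be a generator which does not occur in $v$. If
$vx\in R$ then $v\in R$.
\end{proposition}

\begin{proof}
Let $(vxT)^{M}=0$, where $T$ is verbal. By (\ref{subst}) we have $(vyT)^{M}=0$
for all $y\in L$, and linearizing gives
\begin{equation}\label{symm}
\sum_{\sigma\in\Sym(M)}vy_{\sigma(1)}a_{1}\,vy_{\sigma(2)}a_{2}\ldots
vy_{\sigma(M)}a_{M}=0\qquad(y_{i}\in L,\ a_{i}\in T).
\end{equation}
Let $N\geq1$, and let $G=\Sym(N)$ act on the left on $A^{N}$ and on
$A^{\otimes N}$ by permuting places. Let $Y$ be the intersection of the kernels
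of all the linear maps
\[
u_{1}\otimes\ldots\otimes u_{N}\mapsto
a_{0}u_{\pi(1)}a_{1}u_{\pi(2)}\ldots u_{\pi(N)}a_{N}
\qquad(a_{i}\in T,\ \pi\in G).
\]
Then $Y$ is an ideal of $A^{\otimes N}$ and a $G$-submodule. Let $Q$ be the
image of $(vA)^{\otimes N}$ in $A^{\otimes N}/Y$.

We first show that the simple sections of $Q$ have dimension at most $C^{N}$,
where $C=(2M^{2})^{n}$. By Lemma \ref{width}, $Q$ is spanned by the tensors
\[
\xi=\bigotimes_{i=1}^{N}vy_{i1}y_{i2}\ldots y_{ij_{i}}
\qquad(y_{il}\in L,\ 0\leq j_{i}<n).
\]
Let $Q_{k}$ be the submodule spanned by those with $\sum j_{i}\leq k$. Fix $\xi$
with $\sum j_{i}=k$, and say that the letter $y_{il}$ has colour $l$ and number
$i$. Consider all the ways of distributing these $k$ letters among the $N$
places, with at most one letter of each colour in each place. Modulo $Q_{k-1}$
the order of the letters within a place does not matter. So these distributions
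span a submodule $Z$ of $Q_{k}/Q_{k-1}$ containing the image of $\xi$.

Suppose that in some distribution the numbers of the letters of one colour, read
from left to right, have a decreasing subsequence of length $M$. Bring these $M$
letters to the front in their places, and apply (\ref{symm}). This expresses the
distribution in terms of others in which the sequence for this colour is
lexicographically earlier, and the other colours are unchanged. So $Z$ is
spanned by distributions with no such subsequence in any colour. For each colour
there are at most $2^{N}$ choices for the set of places, and at most $M^{2N}$
choices for the sequence. Hence $\dim Z\leq C^{N}$. Since $Q_{k}/Q_{k-1}$ is a
sum of such modules $Z$, our claim follows.

Let $J$ be the annihilator of $Q$ in $FG$, and let $D=FG/J$. As $Q$ is faithful
for the finite dimensional algebra $D$, every simple $D$-module is a section of
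$Q$. So the simple modules for $D\otimes D^{\mathrm{op}}$ have dimension at most
$C^{2N}$. Now choose $N$ and $\varepsilon=\sum\varepsilon_{\sigma}\sigma$ by
applying Lemma \ref{block} to the constant $C^{2}$. The map
$\sigma\mapsto\sigma\otimes\sigma^{-1}$ extends to an algebra homomorphism from
$FG$ to $D\otimes D^{\mathrm{op}}$. This makes $D\otimes D^{\mathrm{op}}$ into a
$G$-module which is annihilated by $\varepsilon$, and so
\begin{equation}\label{eps}
\sum_{\sigma}\varepsilon_{\sigma}\,\sigma\otimes\sigma^{-1}
\in J\otimes FG+FG\otimes J.
\end{equation}

For $b,z\in A^{N}$ let $E(b,z)$ be the image of
$vb_{1}z_{1}\otimes\ldots\otimes vb_{N}z_{N}$ in $Q$. Fix $b$ and $z$, and
define a linear map $\Phi:FG\otimes FG\rightarrow Q$ by
\[
\Phi(\sigma\otimes\tau)=\sigma E(\tau b,z)=E(\sigma\tau b,\sigma z).
\]
Clearly $\Phi$ vanishes on $J\otimes FG$. It also vanishes on $FG\otimes J$,
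because $J$ maps $vb_{1}\otimes\ldots\otimes vb_{N}$ into $Y$, and $Y$ is closed
under right multiplication by $z_{1}\otimes\ldots\otimes z_{N}$. So (\ref{eps})
gives $\sum_{\sigma}\varepsilon_{\sigma}E(b,\sigma z)=0$. It follows that
\[
\sum_{\sigma}\varepsilon_{\sigma}\,
c_{1}z_{\sigma^{-1}(1)}\ldots c_{N}z_{\sigma^{-1}(N)}\,c_{N+1}z_{N+1}=0
\]
for all $c_{i}$ in the ideal $TvA$ and all $z_{i}\in A$. By Lemma \ref{sparse},
$TvA$ is null. Since $(AvA\cap T)^{2}\subseteq TvA$, the ideal $AvA$ is null.
\end{proof}

\section{Rearranging words}

Recall that $e$ is the degree of an identity of $A_{n-1}$. The important feature
of the next result is that the length $4n^{2}Me^{3}$ does not depend on the
number of elements $c_{j}$.

\begin{proposition}\label{words}
Let $v\in A$ and $c_{1},\ldots,c_{s}\in L$. Suppose that there is a null ideal
$I$, a verbal ideal $T$, and an integer $M\geq1$, such that
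\[
vc_{j}\in I\quad\text{and}\quad(vyc_{j}T)^{M}\subseteq I
\]
for all $j$ and all $y\in L$. Then there is a null ideal which contains $vAw$
for every word $w$ of length $4n^{2}Me^{3}$ in $c_{1},\ldots,c_{s}$.
\end{proposition}

\begin{proof}
Let $H$ be the Lie algebra generated by the $c_{j}$, so that Lemma \ref{drop}
applies to the image of $v$ in $A/I$. For a word $w$ in the letters $c_{j}$ let
$I(w)$ be the ideal generated by $vLw$. Put $\ell_{0}=4Me^{3}$. We show that
$I(w)$ is null whenever $w$ has length $\ell_{0}$.

Suppose not. All sufficiently long words are zero in $A$, so there is a greatest
length $\ell\geq\ell_{0}$ of a word $w$ for which $I(w)$ is not null. Let $S$ be
a maximal set of words of length $\ell$ such that $I_{S}=\bigcap_{w\in S}I(w)$
is not null.

Let $w\in S$, and take any factorization $w=w_{0}w_{1}\ldots w_{e}w_{e+1}$. For
$\sigma\in\Sym(e)$ put
$w^{\sigma}=w_{0}w_{\sigma(1)}\ldots w_{\sigma(e)}w_{e+1}$. By Lemma \ref{drop}
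and the identity of $A_{n-1}$ we have
$I(w)\subseteq I+\sum_{\sigma\neq1}I(w^{\sigma})$, and hence
\[
I_{S}^{2}\subseteq I+\sum_{\sigma\neq1}\bigl(I_{S}\cap I(w^{\sigma})\bigr).
\]
One of the ideals on the right is not null. So by the maximality of $S$ we have
$w^{\sigma}\in S$ for some $\sigma\neq1$.

We deduce that some letter occurs in at least $M$ different positions in the
words of $S$. Suppose that this is false, and fix $w\in S$. For each pair of
integers $(a,k)$ with $0\leq a<\ell/2$ and $1\leq k\leq2Me^{2}$, factorize $w$
so that $w_{0}$ has length $a$ and $w_{1},\ldots,w_{e}$ have length $k$. By the
last paragraph there are $i\neq j$ in $\{0,1,\ldots,e-1\}$ such that the letter
in position $a+ik+1$ of $w$ occurs in position $a+jk+1$ of some word in $S$. The
numbers $i,j$ and these two positions determine $(a,k)$, and there are fewer
than $e^{2}\ell M$ possibilities for them. But there are at least $e^{2}\ell M$
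pairs $(a,k)$, which is a contradiction.

So there is a letter $c$, and there are words $u_{i}cu_{i}'\in S$
$(1\leq i\leq M)$, such that the lengths of $u_{1},\ldots,u_{M}$ are strictly
increasing. Linearize the relation $(vycT)^{M}\subseteq I$ in $y$. Since
$vLu_{i}\subseteq vL+I$ and $u_{i}'T\subseteq T$, we obtain
\[
\sum_{\sigma\in\Sym(M)}\ \prod_{i=1}^{M}
vy_{\sigma(i)}u_{\sigma(i)}\,c\,u_{i}'a_{i}\in I
\qquad(y_{i}\in L,\ a_{i}\in T).
\]
Let $I'$ be the sum of $I$ and the ideals $I(w)$ with $w$ of length $\ell+1$.
This is a null ideal. If $\sigma\neq1$ then $\sigma(i)>i$ for some $i$, so that
$u_{\sigma(i)}cu_{i}'$ has length greater than $\ell$, and the term for $\sigma$
lies in $I'$. Hence the term for $\sigma=1$ lies in $I'$ as well. Thus the
product of the ideals $I(u_{i}cu_{i}')T$ is null. This implies that $I_{S}$ is
null, contrary to the choice of $S$.

It follows that the sum $I''$ of $I$ and the ideals $I(w)$ with $w$ of length
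$\ell_{0}$ is null. Apply Lemma \ref{drop} to the image of $v$ in $A/I''$. Words
of length $\ell_{0}$ annihilate $V$, so words of length $n\ell_{0}$ annihilate
$V^{\otimes j}$ for $j<n$, and words of length $n^{2}\ell_{0}$ annihilate $vA$.
\end{proof}

\section{The proof of Theorem \ref{main}}

We first complete the proof of Theorem \ref{universal}. We suppose that
$R\neq A$, and obtain a contradiction.

\subsection{A semiprime quotient}

For $v\in A$ let $P(v)$ be the largest invariant ideal with $vP(v)\subseteq R$.
It contains $R$, and $P(v)\subseteq P(v')$ if $v'\in vA$. For $f\in A$ let
$\langle f\rangle$ be the invariant ideal generated by $f$.

List the elements of $A$ as $f_{1},f_{2},\ldots$, with each element occurring
infinitely often. We define elements $v_{i}\notin R$, starting with $v_{1}=1$.
If $v_{i}\langle f_{i}\rangle^{2}\subseteq R$ and
$v_{i}\langle f_{i}\rangle\not\subseteq R$, we choose $v_{i+1}$ in
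$v_{i}\langle f_{i}\rangle$ but not in $R$. Otherwise we let $v_{i+1}=v_{i}$.
Let $P$ be the union of the ascending chain of ideals $P(v_{i})$.

Suppose that $\langle f\rangle^{2}\subseteq P$. By Lemma \ref{width},
$\langle f\rangle^{2}$ is generated as an invariant ideal by the $n$ elements
$ft_{1}\ldots t_{k}f'$ $(0\leq k<n)$, where $f'$ is a copy of $f$ in new
generators and the $t_{i}$ are further new generators. So
$\langle f\rangle^{2}\subseteq P(v_{i})$ for all large $i$. Taking such an $i$
with $f_{i}=f$, we see that $f\in P(v_{i+1})$. It follows that $B=A/P$ has no
non-zero nilpotent invariant ideal. (This is the analogue of a verbally
semiprime algebra in the theory of PI algebras.) By Lemma \ref{quotient}, $B$ is
a PI algebra.

Let $K$ be the image of $L$ in $B$. If a generator lay in $P$ then some
$P(v_{i})$ would contain all the generators, contradicting Proposition
\ref{cancel}. So $K\neq0$. If $J$ is an abelian invariant ideal of $K$ then $JB$
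is an invariant ideal of $B$, and $(JB)^{n}=0$ by Lemma \ref{width}. So $K$ has
no non-zero abelian invariant ideal, and hence no non-zero nilpotent invariant
ideal.

Let $E$ be the algebra of operators on $K$ generated by $1$ and $\ad(K)$. For
$y\in K$ let $\Id(y)=yE$ be the ideal of $K$ generated by $y$, and let
$\Id(y)^{m}$ denote its \emph{associative} $m$-th power in $B$.

\begin{lemma}\label{ore}
There are non-zero elements $b,c\in K$, operators $u_{1},\ldots,u_{r}\in E$, and
an integer $m\geq1$, such that
\begin{enumerate}
\item $\Id(b)^{m+1}=0$, but $\Id(y)^{m}\neq0$ for every non-zero $y\in K$,
\item $\Id(c)\subseteq[K,b]u_{1}+\ldots+[K,b]u_{r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Kostrikin's theorem some non-zero $b\in K$ generates an abelian ideal, and
then $\Id(b)^{n}=0$. So we obtain the first statement by choosing $b\neq0$ with
$\Id(b)^{m+1}=0$ and $m$ as small as possible. Let $J$ be the invariant ideal of
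$K$ generated by $b$.

For $\alpha=\sum\alpha_{\sigma}\sigma\in F\Sym(k)$ let $J_{\alpha}$ be the span
of the elements
\begin{equation}\label{jalpha}
g\sum_{\sigma}\alpha_{\sigma}\,a_{0}u_{\sigma(1)}a_{1}\ldots u_{\sigma(k)}a_{k}
\qquad(g\in K,\ a_{i},u_{i}\in E).
\end{equation}
This is an invariant ideal of $K$. Now $E$ is a homomorphic image of a
subalgebra of $B^{\mathrm{op}}\otimes B$, and so it is a PI algebra. By the
exponential bound quoted in Section 2, the $k!$ monomials in (\ref{jalpha}) are
linearly dependent modulo the identities of $E$ when $k$ is large. So
$J_{\alpha}=0$ for some $\alpha\neq0$.

Choose $k$ as small as possible such that $J_{\alpha}\cap J=0$ for some non-zero
$\alpha\in F\Sym(k)$. For $k=1$ we have $J_{\alpha}=K$, so $k=r+1$ with
$r\geq1$. Let $\beta\in F\Sym(r)$ be the sum of the terms of $\alpha$ which fix
$r+1$. After renumbering the $u_{i}$ we may assume that $\beta\neq0$. Then
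$J_{\beta}\cap J$ is a non-zero invariant ideal, so it is not abelian, and
$[J_{\beta},J]\neq0$. If $b$ centralized $J_{\beta}$ then, by the argument used
for (\ref{subst}), so would all its images under substitutions, and hence so
would $J$. So we can choose $g$, $a_{i}$ and $u_{i}$ such that
\[
c=g\sum_{\sigma\in\Sym(r)}\beta_{\sigma}\,
a_{0}u_{\sigma(1)}a_{1}\ldots u_{\sigma(r)}a_{r}\ad(b)\neq0.
\]
For any $u_{r+1}\in E$ the element
\[
g\sum_{\sigma\in\Sym(r+1)}\alpha_{\sigma}\,
a_{0}u_{\sigma(1)}a_{1}\ldots u_{\sigma(r)}a_{r}\ad(b)\,u_{\sigma(r+1)}
\]
lies in $J_{\alpha}\cap J$, and so it is zero. The terms in which $\sigma$ fixes
$r+1$ add up to $cu_{r+1}$, and each of the others lies in $[K,b]u_{i}$ for some
$i\leq r$.
\end{proof}

The point of the second statement is that every element of $\Id(c)$, however
long, is a single value of one fixed polynomial. This will give us an exponent
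$M$ in Proposition \ref{words} which does not depend on $s$.

\subsection{The contradiction}

Lift $b$ and $c$ to $L$, and lift the $u_{i}$ to polynomials in the operators
$\ad(x_{j})$. Let $X$ be the finite set of generators which occur in these
lifts. If $\theta$ is a substitution and $z=(z_{1},\ldots,z_{r})\in L^{r}$, set
\[
h(z)=\sum_{i=1}^{r}[z_{i},b]u_{i},\qquad
h_{\theta}(z)=\sum_{i=1}^{r}[z_{i},b\theta](u_{i}\theta),
\]
where $u_{i}\theta$ is obtained by replacing each $\ad(x_{j})$ by
$\ad(x_{j}\theta)$.

Let $t,t_{1},\ldots,t_{p-2}$ and the entries of the $r$-tuples
$z^{1},\ldots,z^{m}$ be distinct generators outside $X$. By the second part of
Lemma \ref{ore} there are $q^{k}\in L^{r}$ such that
\begin{equation}\label{rel1}
[c,t_{1},\ldots,t_{k}]-h(q^{k})\in P\qquad(0\leq k\leq p-2).
\end{equation}
The images in $K$ of $c$, $[t,c]$ and $h(z^{i})$ all lie in $\Id(b)$. Since
$tc=[t,c]+ct$, the first part of the lemma gives
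\begin{equation}\label{rel2}
h(z^{1})\ldots h(z^{m})\,c\in P,\qquad h(z^{1})\ldots h(z^{m})\,tc\in P.
\end{equation}
Let $v_{*}$ be one of the $v_{i}$, chosen so that $P(v_{*})$ contains the
finitely many elements in (\ref{rel1}) and (\ref{rel2}).

Let $f$ be a copy of the second element in (\ref{rel2}), written in generators
which do not occur in $v_{*}$. For each $k<n$ we have $v_{*}w_{k}f\in R$, where
$w_{k}$ is a product of $k$ further new generators. Applying (\ref{subst}) to
these $n$ elements, we find a verbal ideal $T$ and an integer $M$ such that
\begin{equation}\label{uniform}
\bigl(v_{*}w\,h_{\theta}(z^{1})\ldots h_{\theta}(z^{m})\,y\,(c\theta)\,T\bigr)^{M}=0
\end{equation}
for all substitutions $\theta$, all $z^{1},\ldots,z^{m}\in L^{r}$, all $y\in L$,
and all products $w$ of fewer than $n$ elements of $L$. Having fixed $M$, we put
$s=4n^{2}Me^{3}$.

The span of the elements $c\theta$ is an invariant ideal of $L$. Indeed, if
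$y\in L$ then $[c\theta,y]$ is the coefficient of $\lambda$ in the image of
$c\theta$ under the substitution $x_{i}\mapsto x_{i}+\lambda[x_{i},y]$, and $F$
is infinite. The image of this ideal in $K$ is not zero, so it is not nilpotent.
Hence there are substitutions $\theta_{1},\ldots,\theta_{s}$ such that, with
$c_{j}=c\theta_{j}$,
\[
g=[c_{1},c_{2},\ldots,c_{s}]\notin P.
\]
By Lemma \ref{ore} there are elements $g_{1},\ldots,g_{m}$ in the ideal of $L$
generated by $g$ with $g_{1}\ldots g_{m}\notin P$. In particular this product is
not in $P(v_{*})$. So $v_{*}w((g_{1}\ldots g_{m})\varphi)\notin R$ for some
substitution $\varphi$ and some product $w$ of fewer than $n$ elements of $L$.
Replacing each $\theta_{j}$ by $\theta_{j}\varphi$, and each $g_{i}$ by
$g_{i}\varphi$, we may assume that
\[
v=v_{*}w\,g_{1}g_{2}\ldots g_{m}\notin R.
\]

Fix $j$. Each $g_{i}$ lies in the ideal of $L$ generated by $c_{j}$. By Lemma
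\ref{width}, applied to $\ad(L)$, this ideal is spanned by the elements
$[c_{j},y_{1},\ldots,y_{k}]$ with $k\leq p-2$ and $y_{1},\ldots,y_{k}\in L$.
Since $h_{\theta_{j}}$ is linear and $P(v_{*})$ is invariant, (\ref{rel1}) shows
that $g_{i}\equiv h_{\theta_{j}}(z^{ij})$ modulo $P(v_{*})$ for some
$z^{ij}\in L^{r}$. Put
\[
v^{(j)}=v_{*}w\,h_{\theta_{j}}(z^{1j})\ldots h_{\theta_{j}}(z^{mj}).
\]
Then $v-v^{(j)}\in R$, and $v^{(j)}c_{j}\in R$ by (\ref{rel2}).

Let $I$ be the ideal generated by the $2s$ elements $v-v^{(j)}$ and
$v^{(j)}c_{j}$. It is a null ideal containing all the $vc_{j}$, and
(\ref{uniform}) shows that $(vyc_{j}T)^{M}\subseteq I$ for all $j$ and all
$y\in L$. Since $g$ is a linear combination of words of length $s$ in the
$c_{j}$, Proposition \ref{words} shows that $vAg$ is contained in a null ideal.
But $v\in AgA$, because $m\geq1$. So $(AvA)^{2}$ is null, and $v\in R$. This
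contradiction proves Theorem \ref{universal}.

\subsection{Other fields, and the case $n=p$}

The relations (\ref{lin}) are multilinear, so $A_{p-1}=F\otimes A^{0}$, where
$A^{0}$ is the algebra defined in the same way over GF$(p)$. Expanding the
coefficients of a multilinear identity of $A_{p-1}$ in a basis for $F$ over
GF$(p)$, we obtain a non-zero multilinear identity $f(z_{1},\ldots,z_{k})$ of
$A^{0}$. It remains valid after any extension of scalars. So $f$ is an identity
of $A(L)$ for every $(p-1)$-Engel Lie algebra $L$ of characteristic $p$.

Now let $L$ be any $n$-Engel Lie algebra of characteristic $p$, with $n\leq p$,
and let $Z$ be its centre. Applying (\ref{engel}) to $\ad(L)$, we see that $L/Z$
is $(p-1)$-Engel. So the values of $f$ on $A(L)$ map $L$ into $Z$, and $A(L)$
satisfies the identity $f(z_{1},\ldots,z_{k})z_{k+1}$. This proves Theorem
\ref{main}, with $e(p)=k+1$.

\section{Nilpotent ideals and dimension}

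In this section $L$ is as in Theorem \ref{main}, and we write $e=e(p)$. Finitely
many generators of $A^{0}$ generate a nilpotent algebra. So, passing to $L/Z$ as
above, any $d$ operators $\ad(y)$ generate a nilpotent subalgebra of $A(L)$, of
index bounded in terms of $d$ and $p$.

\begin{proof}[Proof of Theorem \ref{fitting}]
We use a well known argument of Levitzki and Amitsur (see \cite{rowen}). Let $B$
be $A(L)$ with 1 adjoined, and let $x\in\gamma_{e}(L)$. Then $\ad(x)\in U^{e}$
for some nilpotent subalgebra $U$ of $A(L)$. Let $j\geq e$, and take
$a_{i}\in U^{j-i+1}BU^{i}$ for $1\leq i\leq e$. If $l<i$ then
$a_{i}a_{l}\in BU^{j+1}B$, so the identity of degree $e$ shows that
$a_{1}a_{2}\ldots a_{e}\in BU^{j+1}B$. These products span $(U^{j}B)^{e}U^{e}$,
and hence
\[
(BU^{j}B)^{e+1}\subseteq BU^{j+1}B.
\]
Since $U$ is nilpotent, $BU^{e}B$ is nilpotent. It contains $\ad(y)$ for every
$y$ in the ideal of $L$ generated by $x$, and so that ideal is nilpotent.
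\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
Let $L$ be generated by $y_{1},\ldots,y_{d}$, and consider words in the ordered
letters $\ad(y_{1})<\ldots<\ad(y_{d})$. If a word has a strictly decreasing
subsequence of length $e$, write it as $w_{0}w_{1}\ldots w_{e}$, where
$w_{1},\ldots,w_{e}$ start with the letters of this subsequence. The identity of
$A(L)$ expresses it in terms of lexicographically earlier words of the same
length. So $A(L)$ is spanned by words which are unions of $e-1$ non-decreasing
subsequences. There are at most $e^{N}2^{e(N+d)}$ such words of length $N$.

Cut such a word at each point where one of the subsequences moves on to a new
letter. This gives at most $ed$ segments, each involving fewer than $e$
different letters. There is an integer $k$, depending only on $p$, such that a
segment of this kind is zero if its length is at least $k$. So only words of
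length $N<edk$ are needed. Hence $L$ has class at most $edk$, and
\[
\dim L\leq d\sum_{N<edk}e^{N}2^{e(N+d)}\leq C^{d}
\]
for a constant $C$ depending only on $p$.
\end{proof}

\section{Groups of exponent $p$}

The associated Lie ring of $R(d,p)$ is a $d$ generator $(p-1)$-Engel Lie algebra
over GF$(p)$, and it has the same order as the group (see \cite{vlbook}). So
Theorem \ref{dimension} gives $|R(d,p)|\leq p^{C^{d}}$.

For the lower bound let $p\geq5$, and let $G=R(d,p)$ have free generators
$g_{1},\ldots,g_{d}$. By Razmyslov's theorem \cite{raz71} (see also
\cite{vlbook}) there are finite groups of exponent $p$ of arbitrarily large
class. Consider the commutators
\[
[g_{i_{1}},g_{i_{2}},\ldots,g_{i_{k}}]\qquad(i_{1}<i_{2}<\ldots<i_{k}).
\]
None of them lies in $\gamma_{k+1}(G)$, for otherwise every finite group of
exponent $p$ would satisfy $\gamma_{k}=\gamma_{k+1}$. The endomorphism of $G$
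which fixes $g_{i_{1}},\ldots,g_{i_{k}}$ and sends the other generators to 1
fixes one of these commutators of weight $k$ and kills the rest. So they are
linearly independent in $\gamma_{k}(G)/\gamma_{k+1}(G)$, and this factor has
order at least $p^{\binom{d}{k}}$. Multiplying over $k=1,2,\ldots,d$ gives
$|G|\geq p^{2^{d}-1}$, which completes the proof of Theorem \ref{groups}.

\end{document}
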